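\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4wide,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\re}{Re}
\begin{document}
\title[Elastic collisions without integrability]{Elastic soliton collisions for non-integrable wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Solitons are widely expected to collide without radiating only when the equation is completely integrable. We disprove this expectation for the wave equation $\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0$ on the line. For every speed $0<v<1$, we construct an infinite-dimensional family of smooth potentials $W$ for which a kink and an antikink with velocities $\pm v$ cross and leave with the same velocities, with no radiation. On a fixed interval around the vacuum, $W'$ can be any odd analytic function close to the sine and with the same slope at $0$, for example a polynomial or a double sine-Gordon nonlinearity.

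The potential is obtained by solving an inverse problem. Along each null line, the absence of radiation is an Abel equation, which determines $W$ at one new value of the field. An explicit Mellin symbol shows that this process ends at a second vacuum, where $W$ is automatically smooth.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
We consider the semilinear wave equation on the line
\begin{equation}\label{wave}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\qquad (t,x)\in\R^2,
\end{equation}
where $W\geq0$ is smooth. Solutions of finite energy are global, and they conserve
\[
E=\int\Big(\frac12\phi_t^2+\frac12\phi_x^2+W(\phi)\Big)dx\quad\text{and}\quad P=-\int\phi_t\phi_x\,dx .
\]
The equation is invariant under translations, reflections and Lorentz boosts. The zeros of $W$ are the \emph{vacua}. Two consecutive vacua at which $W''>0$ are connected by a monotone stationary solution $H$, with $(H')^2=2W(H)$, called a \emph{kink}. For $0<v<1$, set
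\[
\gamma=(1-v^2)^{-\frac12},\qquad \sigma=\gamma v .
\]
The traveling waves $H(\pm\gamma(x\pm vt))$ are the solitons of \eqref{wave}.

For $W=1-\cos\phi$, equation \eqref{wave} is the integrable sine-Gordon equation. Its solution
\begin{equation}\label{sg}
\phi_0(t,x)=4\arctan\frac{\sinh\sigma t}{v\cosh\gamma x}
\end{equation}
(see \cite{PS}) is a \emph{pure two-soliton}: it converges in the energy space to a sum of two solitons both as $t\to-\infty$ and as $t\to+\infty$. The velocities are the same at both ends, and the collision is called \emph{elastic}.
\smallbreak

Since the work of Zabusky and Kruskal \cite{ZK}, elastic collisions have been regarded as a signature of integrability. The rigorous results on non-integrable models point the same way. Inelasticity was proved in asymptotic regimes by Martel and Merle for the quartic gKdV equation \cite{MM1,MM2}, by Mu\~noz for general gKdV equations \cite{Mu}, and by Perelman for nonlinear Schr\"odinger equations \cite{Pe}. For the 5D energy critical wave equation, Martel and Merle proved it for arbitrary speeds, under a non-cancellation condition \cite{MM3,MM4}. The introduction of \cite{MM3} records the general belief that pure multi-solitons go together with integrability.

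For equation \eqref{wave}, radiation is seen in simulations of the $\phi^4$ and double sine-Gordon models \cite{CSW,CPS}. Chen and Jendrej \cite{CJ} constructed multi-kinks in one direction of time. Moutinho \cite{Mo} showed that slow kink-kink collisions in the $\phi^6$ model are elastic up to any power of the speed, and left exact elasticity open. For the related question of breathers, the rigidity of the sine-Gordon equation under analytic perturbations is studied in \cite{BMW,De}. Non-integrable equations with two-soliton formulas are known among the equations defined by a Hirota bilinear form \cite{Hi}. To our knowledge, for the nonlinear wave, gKdV and Schr\"odinger equations, every known pure two-soliton solves an integrable equation.
\smallbreak

We show that \eqref{wave} has pure two-solitons for many non-integrable potentials.

\begin{theorem}\label{th}
Let $0<v<1$. There exists $\epsilon>0$ with the following property. Let $f_*$ be an odd holomorphic function on the disc $|s|<3$, real on the real axis, such that
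\begin{equation}\label{fstar}
f_*'(0)=1,\qquad \sup_{|s|<3}|f_*(s)-\sin s|\leq\epsilon .
\end{equation}
Then there exist $\omega>2$ and an even function $W\in C^\infty(\R)$ such that the following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{Prescribed nonlinearity.} $W'=f_*$ on $[-2,2]$. Moreover, $W=0$ and $W''=1$ at the points $0,\pm\omega$, and $W>0$ elsewhere.
\item \emph{Elastic collision.} Equation \eqref{wave} has a smooth solution $\phi$, odd in $t$, even in $x$ and with range $(-\omega,\omega)$, such that
\begin{equation}\label{elastic}
\big\|\big(\phi-\mathbf H_\pm,\partial_t(\phi-\mathbf H_\pm)\big)(t)\big\|_{H^1\times L^2}\leq Ce^{-\sigma|t|}\quad\text{as } t\to\pm\infty .
\end{equation}
Here $H$ is a kink with $H(-\infty)=\omega$ and $H(+\infty)=0$, and
\[
\mathbf H_+(t,x)=H(\gamma(x-vt))+H(-\gamma(x+vt))-\omega,\qquad \mathbf H_-(t,x)=-\mathbf H_+(-t,x).
\]
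\end{enumerate}
\end{theorem}

For instance, $f_*$ can be the double sine-Gordon nonlinearity $(1+2\kappa)^{-1}(\sin s+\kappa\sin2s)$ with $\kappa$ small, or a Taylor polynomial of the sine of high degree. By the classification of Zhiber and Shabat \cite{ZS}, a nonlinear equation $\partial_t^2\phi-\partial_x^2\phi+f(\phi)=0$ has higher symmetries only if $f(s)=c_1e^{\lambda s}+c_2e^{-\lambda s}$ or $f(s)=c_1e^{\lambda s}+c_2e^{-2\lambda s}$, for some complex constants. Thus the equation in Theorem~\ref{th} is not integrable unless $f_*(s)=\lambda^{-1}\sin\lambda s$. It is not a sine-Gordon equation modified outside the range of the solution: the non-integrable part of $W$ shapes the solitons themselves, and governs the small waves around the vacuum $0$.

By \cite{CJ}, a solution converging exponentially to a given sum of kinks with distinct velocities is unique. Using translations and boosts, it follows that all such collisions of the two incoming solitons in \eqref{elastic} with relative speed $2v/(1+v^2)$ are elastic.

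The theorem also limits what can be proved in the opposite direction. In the class of smooth potentials, non-integrability does not imply inelasticity at a given speed. Near the sine-Gordon equation, neither does any condition on the potential in a neighborhood of the outer vacuum, within the class \eqref{fstar}. On the other hand, $W$ depends on $v$ and is only shown to be $C^\infty$. We do not know whether it can be chosen analytic, and we make no claim about other speeds or about three solitons.

\subsection{Outline of the proof}
As in \cite{MM3}, radiation is studied in the region outside the solitons. The roles of the data and of the unknown are however exchanged: we impose the absence of radiation and solve for $f=W'$.
\smallbreak

First, far to the right of the kinks, we take the solution generated by the two exponential tails of \eqref{sg}, and we continue it to the left with $x$ as the evolution variable. The result $\phi$ is odd in $t$. It remains to make it even in $x$, that is, to make $\phi_t(0,\cdot)$ even. Now $\phi_t(0,-q)$ is the integral of $f(\phi)$ along the null half-line $t-x=q$, on which $\phi$ has a non-degenerate maximum $s(q)$, increasing in $q$. Prescribing $\phi_t(0,\cdot)$ is therefore a \emph{nonlinear Abel equation}, which determines $f$ at the level $s(q)$ from its values at lower levels. Evenness puts no constraint on the half-line $q<0$, and this is why $f$ is free on $[-2,2]$. Section~\ref{s3} solves the equation on bounded intervals. The recovery of a nonlinearity by a Volterra equation goes back at least to \cite{CD}, and the role of the turning point is that of the classical Herglotz--Wiechert inversion (see \cite{GV}).
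\smallbreak

The main step, in Section~\ref{s4}, is to \emph{continue the construction up to $q=+\infty$}. There the solution is close to a new vacuum $\omega$, whose position is not known in advance. At main order, the equation becomes a multiplicative convolution, with symbol
\[
\frac{\Gamma(-\nu_+)\Gamma(-\nu_-)}{\Gamma(-\beta)},\qquad \nu_\pm=\frac\beta2\pm\frac{\sqrt{1+\sigma^2\beta^2}}{2\gamma}.
\]
The only zero of this function with $\re\beta<2$ is $\beta=0$, and it corresponds to moving $\omega$. This gives the decay needed to close a bootstrap argument.
\smallbreak

Finally, we prove in Section~\ref{s5} that \emph{$W$ is smooth at $\omega$}, by the Mellin method of Kondrat'ev \cite{Ko}. The tail of one kink, when it meets the other, produces infinitely many free exponential waves. The exponents of these waves are exactly the poles of the symbol, so that cancelling them creates no singular term in $f$. The zeros of the symbol are integers, and they only create Taylor coefficients.

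\subsection{Notation}
We write $\nabla=(\partial_t,\partial_x)$ and $\mathbb N=\{0,1,\dots\}$. The \emph{right cone} of a point $(t,x)$ is the set $\{(t',x'):|t'-t|\leq x'-x\}$. Let
\[
a=e^{\gamma(x-vt)},\quad b=e^{-\gamma(x+vt)},\quad \zeta=b/a=e^{-2\gamma x},\quad \xi=\log a .
\]
In the coordinates $(a,\zeta)$, set $D=a\partial_a$ and $Z=\zeta\partial_\zeta$. Then $\partial_t=-\sigma D$, $\partial_x=\gamma(D-2Z)$ and
\begin{equation}\label{L}
L:=\partial_x^2-\partial_t^2-1=D^2-4\gamma^2DZ+4\gamma^2Z^2-1 .
\end{equation}
For a function of one positive variable $s$, we also write $D=s\partial_s$. We have $L(a^\beta\zeta^n)=p_n(\beta)a^\beta\zeta^n$, where
\[
p_n(\beta)=\gamma^2(\beta-2n)^2-\sigma^2\beta^2-1=(\beta-\beta_n^-)(\beta-\beta_n^+),\qquad
\beta_n^\pm=2n\gamma^2\pm\sqrt{1+4n^2\gamma^2\sigma^2}.
\]
Note that $\beta_0^\pm=\pm1$, $\beta_1^-=1$ and $\beta_1^+>3$. Since $p_n(n)=n^2-1$, we have $\beta_n^->n$ for real $n>1$. Last, set
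\begin{equation}\label{rho}
\rho=\min_{x>0}\big(e^{\gamma(1-v)x}+e^{-\gamma(1+v)x}\big)=\Big(\frac{1+v}2\Big)^{-\frac{1+v}2}\Big(\frac{1-v}2\Big)^{-\frac{1-v}2}\in(1,2).
\end{equation}

\section{Preliminaries}
This section collects three linear tools.

\subsection{On Abel equations}
Let $k$ be of class $C^3$ on $\{z_0\leq y\leq z\leq z_1\}$, with $k(z,z)\neq0$. Set
\[
\cT G(z)=\int_{z_0}^z\frac{k(z,y)G(y)}{\sqrt{z-y}}\,dy,\qquad IG(z)=\int_{z_0}^z\frac{G(y)}{\sqrt{z-y}}\,dy .
\]
\begin{lemma}\label{abel}\leavevmode
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $R\in C^1$ and $R(z_0)=0$, there is a unique continuous $G$ with $\cT G=R$. It satisfies
\[
|G(z)|\lesssim\sup_{y\leq z}I(|R'|)(y),\qquad \|G\|_{C^{1/2}}\lesssim\|R\|_{C^1}.
\]
\item If $R$, extended by $0$ to the left, is $C^{1+\alpha}$ with $\alpha\in\{\frac14,\frac34\}$, then $G$, extended by $0$, is $C^{\alpha+1/2}$.
\item If $z_0<z'<z''<z_1$ and $G$ is continuous, then
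\[
\|G\|_{C^{1/2}[z'',z_1]}\lesssim\|\cT G\|_{C^1[z',z_1]}+\|G\|_{L^\infty}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Fubini's theorem, $I\cT G(z)=\int_{z_0}^z\tilde k(z,y)G(y)\,dy$, where
\[
\tilde k(z,y)=\int_0^1\frac{k(y+\tau(z-y),y)}{\sqrt{\tau(1-\tau)}}\,d\tau .
\]
Since $I$ is injective, $\cT G=R$ is equivalent to the Volterra equation of the second kind
\[
\pi k(z,z)G(z)+\int_{z_0}^z\partial_z\tilde k(z,y)G(y)\,dy=(IR)'(z).
\]
In (i) and (ii), $(IR)'=I(R')$. The operator $I$ maps $L^\infty$ to $C^{1/2}$, and maps $C^\alpha$ functions vanishing at $z_0$ to $C^{\alpha+1/2}$ for $\alpha=\frac14,\frac34$ (see \cite{HL}). This proves (i) and (ii). For (iii), cut $R=\cT G$ smoothly into a part supported in $[z',z_1]$, which is $C^1$, and a bounded part supported strictly to the left of $z''$. The image of the latter by $I$ is smooth on $[z'',z_1]$.
\end{proof}

These operators arise as follows. Let $\varphi(q,t)$ and $w(q,t)$ be of class $C^{10}$. Assume that $\varphi(q,\cdot)$ has a single critical point in the compact set $\{\varphi\geq z_0\}$, and that this point is a non-degenerate maximum at which $w\neq0$. Assume that the critical value $z(q)$ satisfies $z'>0$. Then, for $G$ supported in $[z_0,\infty)$,
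\begin{equation}\label{morse}
\int G(\varphi(q,t))\,w(q,t)\,dt=\cT G(z(q))
\end{equation}
with a kernel $k$ as above. Indeed, write $\varphi=z(q)-\tau^2$. Then $k$ is the even part in $\tau$ of $w\,\partial t/\partial\tau$, taken at $\tau^2=z-y$, and an even $C^7$ function is a $C^3$ function of $\tau^2$. The bounds on $k$ depend only on the $C^{10}$ norms and on the non-degeneracy.

\subsection{On the Klein--Gordon equation in the space direction}
For $a_1,T>0$, let
\[
\Sigma=\{x\geq0,\ t+x\geq T,\ a\leq2a_1\}.
\]
On $\Sigma$, we have $b\leq\min(a,e^{-\sigma T})$. The right cone of a point of $\Sigma$, truncated at $a=2a_1$, is a compact subset of $\Sigma$.

\begin{lemma}\label{side}
Let $n\geq1$ be real and let $Lw=Vw+F$ on $\Sigma$. Assume that $|w|+|\nabla w|\leq\zeta^n$ for $a\geq a_1$, and that $|V|\leq\nu(\xi)$ with $\int_{-\infty}^{\log2a_1}\nu\leq C_0$.
\begin{enumerate}[label=\emph{(\roman*)}]
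\item If $n=1$ and $F=0$, then $|w|+|\nabla w|\lesssim b$.
\item If $n>1$ and $|F|\leq a^\mu\zeta^n$ with $\mu\leq n$, then $|w|+|\nabla w|\lesssim a^\mu\zeta^n$.
\end{enumerate}
The constants are independent of $T$. The bound at a point only uses the assumptions in its right cone.
\end{lemma}
\begin{proof}
After multiplication by a cut-off function of $a$, we may assume that $w=0$ near $a=2a_1$. This adds a source $O(\zeta^n)$ supported in $a\geq a_1$. With $\tau=\gamma(t-vx)$, we have $L=\partial_\xi^2-\partial_\tau^2-1$ and
\[
w(\tau,\xi)=\iint J(\tau'-\tau,\xi'-\xi)\,Lw(\tau',\xi')\,d\tau'd\xi',\qquad J(\tau,\xi)=\tfrac12I_0\big(\sqrt{\xi^2-\tau^2}\big)\mathbf 1_{|\tau|<\xi},
\]
where $I_0$ is the modified Bessel function. The kernel satisfies $J\geq0$ and $|\partial_\tau J|\leq\partial_\xi J$ as measures. For $\kappa=\sqrt{1+\lambda^2}$,
\[
\int J(\tau,\xi)e^{-\lambda\tau}d\tau=\kappa^{-1}\sinh\kappa\xi .
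\]
Take $\lambda=2n\gamma\sigma$, so that $a^{\beta_n^-}\zeta^n=e^{-\lambda\tau-\kappa\xi}$. Fix a right cone, and let $M(\xi)$ be the supremum in $\tau$ of $(|w|+|\nabla w|)e^{\lambda\tau+\kappa\xi}$ in this cone. In case (ii), we obtain
\[
M(\xi)\lesssim1+\int_\xi^{\log2a_1}\big(\nu(\xi')M(\xi')+e^{(\mu-\beta_n^-)\xi'}\big)d\xi' .
\]
In case (i), the same holds without the exponential term. We conclude by Gronwall's lemma, using $\beta_1^-=1$ in case (i) and $\mu<\beta_n^-$ in case (ii).
\end{proof}

\subsection{Mellin transform}
Let $a_0>0$ be small. We denote by $\cA^\mu$ the space of smooth functions $w$ on $(0,a_0]\times[0,1]$ such that $|D^i\partial_\zeta^jw|\lesssim a^\mu$ for all $i,j$. We use the same notation for functions of one variable. By interpolation,
\begin{equation}\label{interp}
w\in\cA^1\ \text{ and }\ |w|\lesssim a^{5/4}\quad\text{imply}\quad w\in\cA^{6/5}.
\end{equation}
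Here and below, each seminorm in a conclusion is controlled by finitely many seminorms in the assumptions.

If $w\in\cA^\mu$ vanishes near $a=a_0$, then $\hat w(\beta)=\int_0^\infty w\,a^{-\beta-1}da$ is holomorphic for $\re\beta<\mu$, with values in $C^\infty[0,1]$. It decays rapidly on vertical lines, and $w=\frac1{2\pi i}\int\hat w\,a^\beta d\beta$. Moreover, $\widehat{Lw}=L_\beta\hat w$, where
\[
L_\beta=4\gamma^2(Z-\nu_+)(Z-\nu_-),\qquad \nu_\pm=\frac\beta2\pm\frac{\sqrt{1+\sigma^2\beta^2}}{2\gamma},\qquad \nu_+\nu_-=\frac{\beta^2-1}{4\gamma^2}.
\]

\begin{lemma}\label{mellin}\leavevmode
\begin{enumerate}[label=\emph{(\roman*)}]
\item The inverse of $L_\beta$ on $C^\infty[0,1]$ is meromorphic in $\beta$, with polynomial growth in vertical strips. Its poles are simple and lie at the points $\beta_n^\pm$, $n\in\mathbb N$. A residue takes values in the span of those $\zeta^n$ for which $p_n(\beta)=0$.
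\item Let $\cN_\beta F=\gamma[(\beta-2Z)L_\beta^{-1}F](1)$. Then $\cN_\beta\zeta^n=\gamma(\beta-2n)/p_n(\beta)$, and
\begin{equation}\label{K}
\cK(\beta):=\cN_\beta\big[(1+\zeta)^\beta\big]=-\frac{\Gamma(-\nu_+)\Gamma(-\nu_-)}{4\gamma\,\Gamma(-\beta)} .
\end{equation}
\item For $\re\beta$ bounded above and $|\beta|$ large, $|\cK(\beta)|\asymp|\beta|^{-1/2}\rho^{\re\beta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In a vertical strip, $\re\nu_\pm$ is bounded by some integer $N-1$. On Taylor polynomials of degree less than $N$, we have $L_\beta^{-1}\zeta^n=\zeta^n/p_n(\beta)$. On functions vanishing to order $N$, the operators $Z-\nu_\pm$ are inverted by
\[
(Z-\nu)^{-1}F(\zeta)=\int_0^1F(\tau\zeta)\tau^{-\nu-1}d\tau .
\]
The product of these two inverses is symmetric in $\nu_\pm$, hence holomorphic in $\beta$. This proves (i).

Next, $\gamma(\beta-2Z)L_\beta^{-1}=-\frac1{4\gamma}\sum_\pm(Z-\nu_\pm)^{-1}$. For $\beta<-1$, we have $\nu_\pm<0$ and $\nu_++\nu_-=\beta$. Thus
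\[
-4\gamma\,\cK(\beta)=\int_0^1(1+\tau)^\beta(\tau^{-\nu_+}+\tau^{-\nu_-})\frac{d\tau}\tau
\]
is Euler's Beta function at $(-\nu_+,-\nu_-)$. Formula \eqref{K} follows by analytic continuation. For large $|\beta|$, up to their order, $\nu_\pm=\frac{1\pm v}2\beta+O(|\beta|^{-1})$. Stirling's formula and \eqref{rho} give (iii).
\end{proof}

The lemma will be used in the following form. Let $w$, $g$ and $E$ vanish for $a\geq a_0$, with $g$ a function of one variable, and assume that $Lw=g(a+b)+E$. Since $a+b=a(1+\zeta)$, the Mellin transform of $\partial_xw|_{x=0}$ is
\begin{equation}\label{trace}
\cK(\beta)\,\hat g(\beta)+\cN_\beta\hat E(\beta).
\end{equation}

\section{The inverse problem on bounded intervals}\label{s3}
\subsection{Solutions determined from the right}
We first construct the solution far to the right of the kinks. Let $f_*$ satisfy \eqref{fstar} with $\epsilon\leq1$.

\begin{lemma}\label{ext}
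There exist $r_0>0$, depending only on $v$, and a power series
\[
\Phi(c,b)=\tfrac4v(c-b)+\text{higher order terms},\qquad \Phi(c,b)=-\Phi(b,c),
\]
converging and bounded by $\frac12$ for $|c|,|b|\leq2r_0$, such that $\phi=\Phi(1/a,b)$ solves $\phi_{xx}-\phi_{tt}=f_*(\phi)$. It depends continuously on $f_*$, and $\phi=\phi_0$ for $f_*=\sin$.
\end{lemma}
\begin{proof}
The operator $L$ multiplies $a^{-j}b^l$ by $\gamma^2(j+l)^2-\sigma^2(j-l)^2-1$, which is at least $3$ for $j+l\geq2$. Consider the Banach algebra of power series without constant term, with norm $\sum|\Phi_{jl}|(2r_0)^{j+l}$. Since $f_*(s)-s=O(s^3)$, the map
\[
\Phi\mapsto\tfrac4v(c-b)+L^{-1}(f_*(\Phi)-\Phi)
\]
is a contraction on the ball of radius $32r_0/v$ for $r_0$ small. The remaining assertions follow from uniqueness and from $\phi_0=4\arctan\frac{c-b}{v(1+cb)}$, where $c=1/a$.
\end{proof}

Set $a_1=1/r_0$ and $\cE=\{a\geq a_1,\ b\leq r_0\}$. This region contains the right cones of its points. Since $v<1$, the part of any right cone lying outside $\cE$ is bounded.

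We say that $f$ is \emph{admissible} if it is smooth, odd and globally Lipschitz, and if $f=f_*$ on $[-1,1]$. In this case, the equation
\[
\phi_{xx}-\phi_{tt}=f(\phi)
\]
has a unique smooth solution $\phi[f]$ on $\R^2$ equal to $\Phi(1/a,b)$ on $\cE$. Indeed, this is a semilinear wave equation with evolution variable $-x$. After subtraction of a smooth extension of $\Phi$, it is solved by Picard iteration in right cones. If $f$ is only $C^{m+\alpha}$, with $m\geq1$ and $0\leq\alpha<1$, then $\phi[f]$ is $C^{m+1+\alpha}$ by d'Alembert's formula.

By uniqueness, $\phi=\phi[f]$ is odd in $t$. For $q\in\R$, define
\[
\ell_q=\{t\geq0,\ t-x=q\},\qquad \Omega_q=\{t\geq0,\ t-x\leq q\},\qquad s(q)=\max_{\Omega_q}|\phi| .
\]
The set $\{|t|-x\leq q\}$ contains the right cones of its points. Thus a modification of $f$ outside $[-s(q),s(q)]$ does not change $\phi$ on $\Omega_q$. Integrating $\phi_t-\phi_x$ along $\ell_q$ gives
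\begin{equation}\label{A}
A[f](q):=\phi_t(0,-q)=\int_0^\infty f(\phi(t,t-q))\,dt .
\end{equation}
Suppose that $A[f]=\psi$ on $(-\infty,Q]$, for some $Q>0$ and some even function $\psi$. Then the Cauchy data of $\phi$ at $t=0$ are even on $[-Q,Q]$, and so
\begin{equation}\label{neu}
\phi(t,-x)=\phi(t,x)\quad\text{for }|t|+|x|\leq Q,\qquad \phi_x(t,0)=0\quad\text{for }|t|\leq Q .
\end{equation}

\subsection{Resolution of the nonlinear Abel equation}
We say that $[q_1,q_3]$ is \emph{regular} for $f$ if, with $s_1=s(q_1)$, the following hold.
\begin{itemize}
\item $s_1>1$, $\max_{\ell_{q_1}}\phi=s_1$, and $\phi>-s_1$ on $\Omega_{q_3}$.
\item For $q\in[q_1,q_3]$, the restriction of $\phi$ to $\ell_q$ has exactly one critical point in $\{\phi\geq s_1\}$. This point is a non-degenerate maximum, and $\phi_t>0$ there.
\end{itemize}
In this case, $s(q)$ is the critical value and $s'(q)=\phi_t=-\phi_x>0$ at the critical point.

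\begin{proposition}\label{local}
Let $f_0$ be admissible, let $[q_1,q_3]$ be regular for $f_0$, and let $q_1<q_2<q_3$ and $m\geq10$. Let $\eta$ be smooth, zero for $q\leq q_1$, and small enough in $C^{m+1}[q_1,q_3]$. Then there exists an admissible $f$ such that
\[
f=f_0\ \text{ on }[0,s(q_1)],\qquad \|f-f_0\|_{C^m}\lesssim\|\eta\|_{C^{m+1}},\qquad A[f]=A[f_0]+\eta\ \text{ on }(-\infty,q_2].
\]
The constants depend only on the intervals, on $\|f_0\|_{C^{m+2}}$ on the range of $\phi[f_0]$ in $\Omega_{q_3}$ enlarged by $1$, and on the non-degeneracy in the definition of regularity.
\end{proposition}
\begin{proof}
\textbf{Reformulation.} Fix $s_2\in(s(q_2),s(q_3))$. For $\Lambda$ large and $\delta$ small, let $\mathcal C$ be the set of $h\in C^m[s_1,s_2]$ whose derivatives up to order $m$ vanish at $s_1$, and such that
\[
|h^{(m)}(s)|\leq\delta e^{\Lambda(s-s_1)} .
\]
We extend $h$ by $0$ to $[0,s_1]$, beyond $s_2$ by Seeley's operator \cite{Se}, and then as an odd function. Let $\phi=\phi[f_0+h]$ and $\phi^0=\phi[f_0]$. The difference $w=\phi-\phi^0$ vanishes on $\cE$ and on $\Omega_{q_1}$, and
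\[
w_{xx}-w_{tt}=f_0(\phi)-f_0(\phi^0)+h(\phi).
\]
If $\delta$ is small in terms of $\Lambda$, then $w$ is small in $C^{m+1}(\Omega_{q_3})$. Hence $[q_1,q_3]$ is regular for $f_0+h$, with a critical value $s_h(q)$ such that $s_h(q_2)<s_2<s_h(q_3)$. As long as $s_h(q)\leq s_2$, d'Alembert's formula and Gronwall's lemma give
\begin{equation}\label{wbound}
\|w\|_{C^{m+1}(\Omega_q)}\lesssim\|h\|_{C^m[0,s_h(q)]}\lesssim\delta e^{\Lambda(s_h(q)-s_1)},
\end{equation}
with constants independent of $\Lambda$.

By \eqref{A}, the equation to solve is
\[
\int_{\ell_q}h(\phi)\,dt=\eta(q)-\int_{\ell_q}\big(f_0(\phi)-f_0(\phi^0)\big)dt .
\]
Both sides vanish for $q\leq q_1$. We differentiate $m$ times in $q$ and keep on the left only the term containing $h^{(m)}$. This gives the equivalent equation
\begin{equation}\label{top}
\int_{\ell_q}h^{(m)}(\phi)(-\phi_x)^m\,dt=R_h(q).
\end{equation}
The function $R_h$ contains at most $m-1$ derivatives of $h$, and at most $m$ derivatives of $\phi$ and $\eta$. Thus it is $C^1$, it vanishes for $q\leq q_1$, and by \eqref{wbound},
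\[
|R_h'(q)|\lesssim\|\eta\|_{C^{m+1}}+\delta e^{\Lambda(s_h(q)-s_1)} .
\]

\textbf{Fixed point.} Keep $\phi$ and $R_h$ fixed in \eqref{top}, and regard $h^{(m)}$ on the left as the unknown. By \eqref{morse} and Lemma~\ref{abel}(i), there is a unique solution on $[s_1,s_2]$. Let $\tilde h$ be its $m$-th primitive from $s_1$. Then
\[
|\tilde h^{(m)}(s)|\leq C\|\eta\|_{C^{m+1}}+C\Lambda^{-1/2}\delta e^{\Lambda(s-s_1)} ,
\]
and $\tilde h^{(m)}$ is bounded in $C^{1/2}$. Take $\Lambda=4C^2$ and $\delta=2C\|\eta\|_{C^{m+1}}$. Then $h\mapsto\tilde h$ is a continuous compact map of the closed convex set $\mathcal C$ into itself. Schauder's theorem provides a solution $h$ of \eqref{top}, and $h\in C^{m+1/2}$.

\textbf{Smoothness.} If $h\in C^{m+\alpha}[0,s_2]$ with $\alpha\in\{\frac14,\frac34\}$, then $\phi\in C^{m+1+\alpha}$ and $R_h\in C^{1+\alpha}$. Thus $h\in C^{m+\alpha+1/2}[0,s_2]$ by Lemma~\ref{abel}(ii). In two steps we obtain $h\in C^{m+5/4}$. We then replace $m$ by $m+1$ in \eqref{top} and repeat the argument. Therefore $h$ is smooth, and $f=f_0+h$ has the desired properties.
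\end{proof}

\subsection{First part of the potential}
\begin{proposition}\label{start}
Let $Q>0$ and $m\geq10$. For $\epsilon$ small enough, there exist a smooth even function $\psi$ and an admissible $f^Q$ such that
\[
f^Q=f_*\ \text{ on }[-2,2],\qquad A[f^Q]=\psi\ \text{ on }(-\infty,Q].
\]
As $\epsilon\to0$, $f^Q$ tends to $\sin$ in $C^m$, and $\phi[f^Q]$ tends to $\phi_0$ in $C^m(\Omega_Q)$.
\end{proposition}
\begin{proof}
We have $\partial_t\phi_0>0$. Along $\ell_q$, the function $\log\tan(\phi_0/4)$ is strictly concave and tends to $-\infty$ at both ends. Moreover,
\[
\phi_0(\gamma^{-1},\gamma^{-1})\geq4\arctan(1/\cosh1)>2 .
\]
Thus there exists $q_1<0$ such that $[q_1,Q+1]$ is regular for $\phi_0$, with $s(q_1)>2$.

Let $f_0=\sin+\chi\,(f_*-\sin)$, where $\chi$ is an even cut-off function equal to $1$ on $[-2,2]$ and supported in $(-\frac52,\frac52)$. As $\epsilon\to0$, $\phi[f_0]$ tends to $\phi_0$ with all its derivatives on $\Omega_{Q+1}$. So the same interval is uniformly regular for $f_0$, and $s(q_1)>2$ still holds.

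Let $\psi_0(q)=\partial_t\phi_0(0,-q)=4\gamma/\cosh\gamma q$. Choose a smooth $\tilde\chi$ equal to $1$ for $q\leq q_1$ and to $0$ for $q\geq q_1/2$. Define $\psi$ as the even function such that
\[
\psi=\psi_0+\tilde\chi\,(A[f_0]-\psi_0)\quad\text{for }q\leq0 .
\]
Then $\eta=\psi-A[f_0]$ vanishes for $q\leq q_1$ and tends to $0$ in $C^{m+1}[q_1,Q+1]$. We conclude by Proposition~\ref{local}.
\end{proof}

\section{Construction of the potential up to the vacuum}\label{s4}
Throughout, $W(s)=\int_0^sf$. Given $\omega$, we set
\begin{equation}\label{ug}
u=\omega-\phi,\qquad g(u)=-f(\omega-u)-u,\qquad\text{so that}\qquad Lu=g(u).
\end{equation}

\begin{proposition}\label{global}
For $\epsilon$ small enough, there exist $\omega>2$, $\alpha>0$ and an odd function $f\in C^\infty(-\omega,\omega)$ such that
\[
f=f_*\ \text{ on }[-2,2],\qquad W>0\ \text{ on }(0,\omega),\qquad W(\omega^-)=0 .
\]
There is a smooth solution $\phi:\R^2\to(-\omega,\omega)$ of \eqref{wave}, odd in $t$ and even in $x$, such that
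\begin{equation}\label{conormal}
g\in\cA^{6/5},\qquad u-\alpha(a+b)\in\cA^{6/5}.
\end{equation}
Moreover, for some kink $H$ from $\omega$ to $0$, for $x\geq0$ and $t$ large,
\begin{equation}\label{tokink}
|\phi-H(\xi)|+|\nabla(\phi-H(\xi))|\lesssim b .
\end{equation}
\end{proposition}

The rest of the section proves this proposition.

\subsection{Bootstrap setting}
Since $\omega$ is not yet known, we use quantities which do not refer to it:
\[
Y=\sqrt{2W},\qquad \cY=1+\frac{dY}{ds}.
\]
Where $|\cY|\leq\frac12$, $Y$ is decreasing and we regard $\cY$ as a function of $Y$. The bootstrap estimate is
\begin{equation}\label{BS}
|(Y\partial_Y)^j\cY|\leq Y^{1/4}\quad\text{for }0\leq j\leq10 .
\end{equation}
For $f=\sin$ and $s$ close to $2\pi$, we have $\cY=1-\sqrt{1-Y^2/4}$. We fix $s_\sharp<2\pi$ such that, for $f=\sin$ and $s\in[s_\sharp,2\pi)$, $Y\leq\frac1{20}$ and \eqref{BS} holds with its right-hand side divided by $4$.

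We will choose successively $T$, $T_1$ and $m_0$ large, then $Q$ large, and finally $\epsilon$ small. Let $f^Q$ and $\psi$ be given by Proposition~\ref{start} with $m=m_0$. For $\epsilon$ small, $\|f^Q-\sin\|_{C^{m_0}}\leq1$, $W>0$ on $(0,s(Q)]$, and \eqref{BS} holds on $[s_\sharp,s(Q)]$ with its right-hand side divided by $2$. Note that $s(Q)$ is close to $2\pi$ and $Y(s(Q))$ is small.

For $Q'\geq Q$, we call \emph{$Q'$-solution} an admissible $f$ such that
\begin{itemize}
\item $f=f^Q$ on $[0,s(Q)]$, and $A[f]=\psi$ on $(-\infty,Q']$;
\item $W>0$ on $(0,s(Q')]$, and \eqref{BS} holds on $[s_\sharp,s(Q')]$.
\end{itemize}
In particular, $f^Q$ is a $Q$-solution. In what follows, $f$ is a $Q'$-solution. The constants never depend on $Q'$. Those which involve at most $m_0$ derivatives of $f$ do not depend on $Q$ or $\epsilon$ either.
\smallbreak

We are free to modify $f$ above $s(Q')$, and we use this to create a vacuum. Let $Y_*=Y(s(Q'))$. Extend $\cY$ to $Y<Y_*$ by Seeley's operator in the variable $\log Y$, using only its values on $[Y_*,eY_*]$, so that $\cY=0$ for $Y\leq Y_*/e$. Define the extension of $Y(s)$ by $dY/ds=\cY-1$. It reaches $0$ at some $s=\omega$, near which $W=\frac12(\omega-s)^2$. We keep this formula for $s>\omega$. With the notation \eqref{ug},
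\begin{equation}\label{uY}
u=\int_0^Y\frac{dY}{1-\cY},\qquad u+g(u)=Y(1-\cY).
\end{equation}
Therefore $g=0$ for $u\leq cY_*$, and by \eqref{BS},
\begin{equation}\label{g}
|D^jg(u)|\lesssim u^{5/4}\quad\text{for }0\leq j\leq10,\quad 0<u\leq\omega+1 .
\end{equation}
In particular, $g'$ is H\"older continuous with exponent $\frac14$. Set
\[
X_m=\sum_{j=0}^m\ \sup_{0<u\leq\omega+1}u^{j-1}|g^{(j)}(u)| .
\]
This quantity is finite, and $X_{10}\lesssim1$. By \eqref{uY}, $u^{m-1}g^{(m)}$ and $(Y\partial_Y)^m\cY$ control each other linearly, given a bound on $X_{m-1}$. Seeley's operator is bounded in every $C^m$. Thus, with $u_*=\omega-s(Q')$,
\begin{equation}\label{seeley}
X_m\leq C\Big(1+\sup_{u_*\leq u\leq\omega+1}u^{m-1}|g^{(m)}(u)|\Big),\qquad C=C(m,X_{m-1}).
\end{equation}

\subsection{Estimates on the solution}
Let $H$ be the stationary solution equal to $\Phi(e^{-\xi},0)$ for large $\xi$. It satisfies $H'=-Y(H)$, so it is a kink from $\omega$ to $0$. Set $\bar u=\omega-H(\xi)$.

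\begin{lemma}\label{shape}
For $T$ and then $Q$ large enough, the following hold on $\Sigma$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $|u-\bar u|+|\nabla(u-\bar u)|\lesssim b$.
\item $u=\alpha a+\alpha'b+O(a^{5/4})$, and the same holds for first derivatives. Here $\alpha\asymp1$ and $|\alpha-\alpha'|\lesssim e^{-\sigma Q'/4}$. In particular, $u\asymp a$.
\item Let $m\geq10$. With constants depending on $X_{m-1}$, for $1\leq j\leq m+1$,
\[
|Z^ju|\lesssim(1+X_m)\,b,\qquad |\nabla^ju|\lesssim(1+X_m)\,a .
\]
Each seminorm of $u$ in $\cA^1$ is bounded in terms of one of the $X_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Proof of (i).} By \eqref{g} and $\partial_\xi\bar u=Y$, we have $\bar u=\alpha a+O(a^{5/4})$ and $D\bar u=\alpha a+O(a^{5/4})$, with $\alpha\asymp1$. The function $w=u-\bar u$ satisfies
\[
Lw=Vw,\qquad V=\int_0^1g'(\bar u+\tau w)\,d\tau ,
\]
and $|w|+|\nabla w|\lesssim b$ for $a\geq a_1$, by Lemma~\ref{ext}. As long as $|w|\leq C_1b$, we have
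\[
|V|\lesssim a^{1/4}+\big(C_1\min(a,e^{-\sigma T})\big)^{1/4}.
\]
For $T$ large in terms of $C_1$, the integral in $\xi$ of the right-hand side is bounded independently of $C_1$. Lemma~\ref{side}(i) and a continuity argument in each right cone prove (i).

\textbf{Proof of (ii).} Let $\bar u_1(\xi)$ be the solution of $L(b\bar u_1)=g'(\bar u)\,b\bar u_1$ which equals $-\partial_b\Phi(e^{-\xi},0)$ for large $\xi$. This equation reads
\[
\bar u_1''-(4\gamma^2-2)\bar u_1'=g'(\bar u)\,\bar u_1 .
\]
Since $g'(\bar u)=O(a^{1/4})$, we obtain $\bar u_1=\alpha'+O(a^{1/4})$ and $\bar u_1'=O(a^{1/4})$. The function $r=w-b\bar u_1$ is $O(b^2)$, with its derivatives, for $a\geq a_1$, and
\[
Lr=Vr+(V-g'(\bar u))\,b\bar u_1=Vr+O(b^{5/4}).
\]
Lemma~\ref{side}(ii) with $n=\mu=\frac54$ gives $|r|+|\nabla r|\lesssim b^{5/4}$, and the expansion follows. By \eqref{neu}, $u_x(Q',0)=0$, which gives the bound on $\alpha-\alpha'$. Then $u\asymp a$ follows from the expansion for small $a$, and from (i) otherwise.

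\textbf{Proof of (iii).} The operator $\zeta^n\partial_\zeta^n=Z(Z-1)\cdots(Z-n+1)$ commutes with $L$. Thus $w_n=\zeta^n\partial_\zeta^nu$ satisfies $Lw_n=g'(u)w_n+F_n$. Here $F_1=0$, and $F_n$ is a linear combination of terms
\[
g^{(i)}(u)\,w_{n_1}\cdots w_{n_i},\qquad i\geq2,\quad n_l\geq1,\quad n_1+\dots+n_i=n .
\]
For $a\geq a_1$, $w_n$ and $\nabla w_n$ are $O(\zeta^n)$ by Lemma~\ref{ext}. We have $|g^{(i)}(u)|\lesssim X_ia^{1-i}$. By induction on $n$, using Lemma~\ref{side}(i) for $n=1$ and Lemma~\ref{side}(ii) with $\mu=1$ for $n\geq2$,
\[
|w_n|+|\nabla w_n|\lesssim(1+X_n)\,a\zeta^n ,
\]
with a constant depending on $X_{n-1}$. This controls the derivatives containing $D$ at most once. The others follow by induction from $D^2u=4\gamma^2(DZ-Z^2)u+u+g(u)$.
\end{proof}

From now on, we replace $a$ and $b$ by $\alpha a$ and $\alpha b$. This changes neither $\zeta$, $D$, $Z$ nor the form of the estimates. We denote by $a_q$ the value of $a$ at $(q,0)$, and we set $a_*=a_{Q'}$. We take $a_0$ so small that $(0,a_0]\times(0,1]$ lies in $\Sigma$. On $\Sigma\cap\Omega_{Q'}$, we have $a\geq a_*$. Hence, by Lemma~\ref{shape} and interpolation,
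\begin{equation}\label{C2}
\nabla^j(u-a-b)=O(a^{5/4})\ \text{ for }j=0,1,\qquad \nabla^2(u-a-b)=O(a^{9/8}).
\end{equation}

\begin{lemma}\label{max}
For $T_1$ large and $T_1\leq q\leq Q'$, the maximum of $|\phi|$ on $\Omega_q$ is reached at a single point. This point lies on $\ell_q$ and is a non-degenerate maximum of $\phi|_{\ell_q}$, at which $\phi_t>0$. Moreover,
\[
\omega-s(q)=\rho\,a_q\big(1+O(a_q^{1/4})\big).
\]
\end{lemma}
\begin{proof}
By \eqref{neu}, it is enough to consider $x\geq0$. A point outside $\Sigma$ belongs to $\cE$ or to $\Omega_T$. There, $|\phi|\leq s(T)\leq\omega-c$ for some $c=c(T)>0$, since $\phi$ is close to $\phi_0$ and $Q\gg T$. In $\Sigma$, we have $\phi>-1$ and $u\asymp a$, so only small values of $a$ matter. There, by \eqref{C2}, $u_t<0$ and $u$ is strictly convex along $\ell_q$. On $\ell_q$,
\[
a+b=a_q\big(e^{\gamma(1-v)x}+e^{-\gamma(1+v)x}\big),
\]
and the conclusion follows from \eqref{rho}.
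\end{proof}

In particular, $Y_*\asymp u_*\asymp a_*$.

\subsection{Bound on higher derivatives}
\begin{lemma}\label{high}
For every $m$, $X_m\leq C_m$.
\end{lemma}
\begin{proof}
We argue by induction on $m>10$. The constants below depend on $m$ and $X_{m-1}$.

\textbf{Differentiation of the boundary condition.} Set $\cI_\pm[F](q)=\int_0^\infty F(q\pm x,x)\,dx$. Integrating $\phi_x\mp\phi_t$ along the two null rays issued from $(q,0)$, and using \eqref{neu}, we get
\begin{equation}\label{rays}
\cI_+[f(\phi)]+\cI_-[f(\phi)]=-2\phi_x(q,0)=0\qquad\text{for }T\leq q\leq Q' .
\end{equation}
Both rays lie in $\Sigma\cup\cE$, and $\cI_\pm[b]\lesssim a_q$. Write $\partial_t=c_\pm Z+c_\pm'(\partial_x\pm\partial_t)$, where $c_\pm\neq0$. Then
\begin{equation}\label{dq}
\frac d{dq}\cI_\pm[F]=c_\pm\cI_\pm[ZF]-c_\pm'F(q,0).
\end{equation}
We have $Z^m[f(\phi)]=f^{(m)}(\phi)(Z\phi)^m+F_m$, where $F_m$ contains at most $m-1$ derivatives of $f$. By Lemma~\ref{shape}(iii) in $\Sigma$ and Lemma~\ref{ext} in $\cE$,
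\[
|F_m|+|ZF_m|\lesssim(1+X_m)\,b .
\]
At $(q,0)$, the derivatives of $f(\phi)$ of order at most $m$ are $O((1+X_m)a_q)$. Differentiating \eqref{rays} $m+1$ times, we obtain
\begin{equation}\label{topq}
\Big|\frac d{dq}\sum_\pm c_\pm^m\,\cI_\pm\big[f^{(m)}(\phi)(Z\phi)^m\big]\Big|\lesssim(1+X_m)\,a_q .
\end{equation}

\textbf{Localization at the turning point.} Let
\[
y=-\log u,\qquad G(y)=u^{m-1}g^{(m)}(u),\qquad z(q)=-\log(\omega-s(q)),\qquad c=\tfrac18\log(2/\rho).
\]
Fix $q_0\in[2T_1,Q']$ and set $z_1=z(q_0)$. Let $\chi$ be a smooth function equal to $0$ for $y\leq z_1-4c$ and to $1$ for $y\geq z_1-3c$. Consider the values of $q$ such that $z_1-2c\leq z(q)\leq z_1$. We split $f^{(m)}$ into $\chi(y)f^{(m)}$ and $\Theta=(1-\chi(y))f^{(m)}$.

Where $a\geq a_1$, we have $f=f_*$, so the contribution to \eqref{topq} is $O(a_q)$. On the rest of the rays, denote by $\phi'$ the derivative of $\phi$ along the ray. We have $|\phi'|\gtrsim a$ on the whole ray of $\cI_-$, and also on the ray of $\cI_+$ wherever $y\leq z(q)-c$. This follows from \eqref{C2} for small $a$, and from Lemma~\ref{shape}(i) otherwise. Thus $|\phi'|\gtrsim a$ on the support of $\Theta(\phi)$. When \eqref{dq} is applied to $\Theta(\phi)(Z\phi)^m$, the only term not yet estimated is the integral of
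\[
\Theta'(\phi)(Z\phi)^{m+1}=\big(\Theta(\phi)\big)'\,\frac{(Z\phi)^{m+1}}{\phi'} .
\]
After one integration by parts, it is bounded by $CX_m\big(a_q+\cI_\pm[a^{-m}b^{m+1}]\big)\lesssim X_ma_q$.

By \eqref{C2}, $y(q,0)=z(q)-8c+o(1)$, so $\chi(y)$ vanishes at $(q,0)$ and on the ray of $\cI_-$. The remaining term is, up to a non-zero constant,
\[
\cI_+\big[(\chi G)(y)\,u^{1-m}(Zu)^m\big]=a_{q_0}\,\cT(\chi G)(z(q)),
\]
by \eqref{morse} with $z_0=z_1-4c$. The kernel of $\cT$ is bounded in $C^3$ and bounded away from zero on the diagonal, uniformly in $q_0$. Indeed, $y$ has bounded derivatives up to order $11$ by Lemma~\ref{shape}(iii). By \eqref{C2}, the maximum is uniformly non-degenerate, $z'\asymp1$, and $Zu\asymp a_{q_0}$ at the maximum.

We have shown that $\|\cT(\chi G)\|_{C^1[z_1-2c,z_1]}\lesssim1+X_m$. Lemma~\ref{abel}(iii) yields
\[
\|G\|_{C^{1/2}[z_1-c,z_1]}\lesssim1+X_m .
\]

\textbf{Conclusion.} The integral of $G$ over an interval of length at most $1$ is $O(X_{m-1})$. Averaging over $[z_1-\theta,z_1]$, we find, for $0<\theta<c$,
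\[
|G(z_1)|\lesssim\theta^{1/2}(1+X_m)+\theta^{-1}.
\]
This covers the levels between $s(2T_1)$ and $s(Q')$. Below $s(2T_1)$, we have $f=f^Q$. By \eqref{seeley}, $X_m\lesssim\theta^{1/2}X_m+\theta^{-1}$, and we conclude by taking $\theta$ small.
\end{proof}

By Lemmas~\ref{shape} and~\ref{high}, \eqref{g} and \eqref{interp}, we have, uniformly in $Q'$,
\begin{equation}\label{unif}
g\in\cA^{6/5},\qquad u-a-\frac{\alpha'}\alpha\,b\in\cA^{6/5}.
\end{equation}

\subsection{Closing the bootstrap estimate}
\begin{lemma}\label{close}
For $m_0$ and then $Q$ large enough, \eqref{BS} holds on $[s_\sharp,s(Q')]$ with its right-hand side divided by $2$.
\end{lemma}
\begin{proof}
\textbf{The convolution equation.} The functions $g(u)$ and $g(a+b)$ vanish for $a\leq ca_*$. For $a\geq ca_*$, we have $|\alpha'-\alpha|\lesssim a^{1/4}$. Thus \eqref{unif} gives $g(u)-g(a+b)\in\cA^{7/5}$, uniformly.

Let $\chi$ be smooth, equal to $1$ on $(0,a_0/2]$ and supported in $(0,a_0)$. Set $w=\chi(a)u$ and $g_1=\chi g$. Then
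\[
Lw=g_1(a+b)+E,\qquad E\in\cA^{7/5}.
\]
By \eqref{neu}, $\partial_xw|_{x=0}=n_1+n_2$, where $n_1\in\cA^1$ is supported in $a\leq a_*$, and $n_2$ is supported in $[a_0/2,a_0]$. By \eqref{trace},
\[
\cK\,\hat g_1=\hat n_1+\hat n_2-\cN_\beta\hat E\qquad\text{for }0<\re\beta<1 .
\]
We now introduce
\[
G(s)=g_1(s)-\frac1s\int_0^sg_1,\qquad \mathcal M(\beta)=\frac{\beta}{(\beta+1)\cK(\beta)} .
\]
Since $\hat G=\frac\beta{\beta+1}\hat g_1$, we have
\begin{equation}\label{G}
G(s)=\frac1{2\pi i}\int_{\re\beta=1/2}\mathcal M(\beta)\big(\hat n_1+\hat n_2-\cN_\beta\hat E\big)s^\beta\,d\beta .
\end{equation}

\textbf{Shift of the contour.} By \eqref{K}, the only zero of $\cK$ in $\re\beta<2$ is a simple zero at $0$. At $\beta=-1$, we have $\{\nu_+,\nu_-\}=\{0,-1\}$, and at $\beta=1$, we have $\{\nu_+,\nu_-\}=\{1,0\}$. So $\cK$ has a pole at both points. Therefore $\mathcal M$ is holomorphic in $\re\beta<2$ and vanishes at $\beta=1$. By Lemma~\ref{mellin}(iii),
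\[
|\mathcal M(\beta)|\lesssim(1+|\beta|)^{1/2}\rho^{-\re\beta}\qquad\text{for }\re\beta\leq\tfrac32 .
\]
For $\re\beta\leq\frac12$, we have $|\hat n_1(\beta)|\lesssim(1+|\beta|)^{-2}a_*^{-\re\beta}$. Letting $\re\beta\to-\infty$, we see that $n_1$ does not contribute to \eqref{G} when $s>\rho a_*$.

The only pole of $\cN_\beta$ in $0<\re\beta<2$ is the simple pole at $1$, and it is cancelled by $\mathcal M$. So we can move the other two terms to the line $\re\beta=\frac43$. This gives
\begin{equation}\label{gain}
|D^jG(s)|\lesssim s^{4/3}\qquad\text{for }0\leq j\leq10,\quad \rho a_*<s\leq a_0/2 .
\end{equation}
By Lemma~\ref{max}, $u_*=\rho a_*(1+O(a_*^{1/4}))$. Since $G\in\cA^{6/5}$ and $\frac65+\frac14>\frac43$, the mean value theorem extends \eqref{gain} to $s\geq u_*$.

\textbf{Conclusion.} From $Y^2=u^2+2\int_0^ug$ and $\cY=1-dY/du$, we obtain $\cY+G(u)/u\in\cA^{2/5}$. Hence
\[
|(Y\partial_Y)^j\cY|\leq C_1Y^{1/3}\qquad\text{for }0\leq j\leq10,\quad u_*\leq u\leq a_0/2 .
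\]
Only a fixed number of derivatives of $f$ has been used, and we take $m_0$ larger than this number. Then $C_1$ is independent of $Q$. Choose $Q$ so large that $C_1Y^{1/12}\leq\frac12$ and $u\leq a_0/2$ at the level $s(Q)$. The improved bound then holds on $[s(Q),s(Q')]$. It was already known on $[s_\sharp,s(Q)]$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{global}}
The set of $Q'\geq Q$ for which a $Q'$-solution exists is an interval containing $Q$.

This interval is closed. Indeed, for bounded $Q'$, the level $Y_*\asymp a_*$ is bounded below. By Lemma~\ref{high}, the extended functions $f$ are bounded in $C^m$ on compact sets, for every $m$. We can thus pass to the limit by Ascoli's theorem.

It has no largest element. Let $f$ be an extended $Q'$-solution. By Lemma~\ref{max} and continuity, $[Q',Q'+2\delta]$ is regular for $f$, for some $\delta>0$. The smooth function $\psi-A[f]$ vanishes for $q\leq Q'$. Let $\chi$ be a cut-off function equal to $1$ near $0$. Then
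\[
\eta(q)=\chi\Big(\frac{q-Q'}{\delta'}\Big)(\psi-A[f])(q)
\]
tends to $0$ in $C^{11}$ as $\delta'\to0$. Proposition~\ref{local} gives an admissible $\tilde f$, equal to $f$ on $[0,s(Q')]$, such that $A[\tilde f]=\psi$ slightly beyond $Q'$. By Lemma~\ref{close} and continuity, \eqref{BS} and $W>0$ hold slightly beyond $s(Q')$.

Thus $Q'$-solutions exist for all $Q'\geq Q$. Let $Q'\to\infty$. Along a subsequence, $\omega$ and $\alpha$ converge, and $\alpha'-\alpha\to0$. By \eqref{unif}, the nonlinearities converge with all their derivatives on compact subsets of $(-\omega,\omega)$. By Lemma~\ref{max} and \eqref{neu}, on any compact subset of $\R^2$ the solutions stay uniformly away from $\pm\omega$. So they converge locally in $C^\infty$ to a solution which is odd in $t$ and even in $x$.

The bound $Y\asymp\omega-s$ near $\omega$ passes to the limit, and so do \eqref{unif} and Lemma~\ref{shape}(i). In $\cE$, estimate \eqref{tokink} follows from Lemma~\ref{ext}. This proves the proposition.

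\section{Smoothness at the vacuum}\label{s5}
Let $f$ and $\phi$ be given by Proposition~\ref{global}. As before, we absorb $\alpha$ into $a$ and $b$.

\subsection{Expansion of the nonlinearity}
\begin{proposition}\label{smooth}
The function $g$ is smooth on $[0,a_0]$, and $g(0)=g'(0)=0$.
\end{proposition}
\begin{proof}
For non-integer $\mu\geq\frac65$, consider the following property.
\begin{itemize}
\item[$(H_\mu)$] There exist a polynomial $P(s)=O(s^2)$ and a symmetric polynomial $U(a,b)$ with linear part $a+b$ and no constant term, both of degree less than $\mu$, such that $g-P\in\cA^\mu$ and $u-U\in\cA^\mu$.
\end{itemize}
Property $(H_{6/5})$ is \eqref{conormal}. We show that $(H_\mu)$ implies $(H_{\mu'})$ for some $\mu'>\mu+\frac16$. Then $g$ has a Taylor expansion of every order at $0$, which can be differentiated, and the proposition follows.

Set $w=u-U$ and $g_1=g-P$. By \eqref{conormal}, $g_1(u)-g_1(a+b)\in\cA^{\mu+1/5}$. Also, $P(u)-P(U)\in\cA^{\mu+1}$. Since
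\[
p_l(j+l)=\gamma^2(j-l)^2-\sigma^2(j+l)^2-1
\]
is symmetric in $(j,l)$, the polynomial $P(U)-LU$ is symmetric. It has no term of degree less than $\mu$, because $Lw\in\cA^\mu$. Let $k$ be the smallest integer larger than $\mu$. We obtain
\begin{equation}\label{ind}
Lw=g_1(a+b)+a^k\sum_{l=0}^k\pi_l\zeta^l+E,\qquad \pi_l=\pi_{k-l},\qquad E\in\cA^{\mu+1/5}.
\end{equation}
Moreover, $\partial_xw=0$ at $x=0$, since $u$ and $U$ are even in $x$.

We call $k$ \emph{resonant} if $p_l(k)=0$ for some $l\in\mathbb N$. In that case $\{\nu_+,\nu_-\}=\{l,k-l\}$ at $\beta=k$. These two integers are positive since $\nu_+\nu_->0$, and they are distinct since $\nu_+\neq\nu_-$.

\textbf{Expansion of $g$.} Cut off $w$, $g_1$ and $a^k$ near $a_0$, and put the resulting errors into $E$. By \eqref{trace},
\begin{equation}\label{indm}
\cK\,\hat g_1=-\cN_\beta\hat E-\hat e(\beta)\sum_{l=0}^k\pi_l\frac{\gamma(\beta-2l)}{p_l(\beta)}+\text{an entire function}.
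\end{equation}
Here $\hat e$ is the transform of the truncation of $a^k$, whose only singularity is a simple pole at $k$. All terms decay rapidly on vertical lines. Thus $\hat g_1$ is meromorphic for $\re\beta<\mu+\frac15$. We examine its possible poles with $\re\beta\geq\mu$.
\begin{itemize}
\item At a non-integer point $\beta_n^\pm$, the right-hand side of \eqref{indm} has at most a simple pole, and $\cK$ has a pole by \eqref{K}. So $\hat g_1$ is regular there.
\item At a non-resonant $k$, $\cK$ has a simple zero. The sum in \eqref{indm} vanishes at $\beta=k$, by the symmetry $l\mapsto k-l$. So the right-hand side is regular, and $\hat g_1$ has at most a simple pole.
\item At a resonant $k$, the right-hand side has at most a double pole. Both Gamma functions in the numerator of \eqref{K} have a pole, so $\cK$ has a pole. Again $\hat g_1$ has at most a simple pole.
\end{itemize}
Choose $\mu+\frac16<\mu'<\mu''<\mu+\frac15$ such that $[\mu',\mu'']$ contains no integer and no point $\beta_n^\pm$. If $k>\mu''$, the terms of degree $k$ are part of the remainders below. Shifting the contour gives $g_1-cs^k\in\cA^{\mu''}$ for some constant $c$. We add $cs^k$ to $P$ if $k<\mu'$.

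\textbf{Expansion of $u$.} Equation \eqref{ind} now reads
\[
Lw-a^k\sum_{l=0}^k\pi_l\zeta^l\in\cA^{\mu''},
\]
with new coefficients $\pi_l=\pi_{k-l}$. By Lemma~\ref{mellin}(i) and a shift of the contour, modulo $\cA^{\mu'}$,
\[
w=\sum c_{n,\pm}\,a^{\beta_n^\pm}\zeta^n+a^k\sum_{l=0}^kc_l\zeta^l+a^k\log a\sum_{p_l(k)=0}\frac{\pi_l}{p_l'(k)}\,\zeta^l .
\]
The first sum runs over the non-integer points $\beta_n^\pm\in[\mu,\mu')$, and $c_l=\pi_l/p_l(k)$ whenever $p_l(k)\neq0$. We insert this expansion into the condition $(D-2Z)w=0$ at $\zeta=1$.

A non-integer $\beta$ is a root of at most one $p_n$, because $\nu_++\nu_-=\beta$. Moreover, $\beta_n^\pm\neq2n$. Hence all the $c_{n,\pm}$ vanish.

If $k<\mu'$ is resonant and $p_l(k)=0$, the coefficient of $a^k\log a$ gives
\[
(k-2l)\,\pi_l\Big(\frac1{p_l'(k)}-\frac1{p_{k-l}'(k)}\Big)=0 .
\]
Since $p_l'(k)=2k-4\gamma^2l$ and $l\neq k-l$, we get $\pi_l=0$. So there is no logarithmic term. The coefficient of $a^k$ then gives $\sum_j(k-2j)c_j=0$. The non-resonant indices cancel in pairs, and thus $c_l=c_{k-l}$ for the resonant pair as well.

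In all cases, $w$ is a symmetric homogeneous polynomial in $(a,b)$ modulo $\cA^{\mu'}$. Adding it to $U$ proves $(H_{\mu'})$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{th}}
By Propositions~\ref{global} and~\ref{smooth}, $W$ is smooth on $[-\omega,\omega]$ and positive except at $0$ and $\pm\omega$. At these three points, $W=W'=0$ and $W''=1$. We extend it to a smooth even function which is positive for $|s|>\omega$. This proves (i).

The solution $\phi$ takes its values in $(-\omega,\omega)$, and $\phi(t,0)\to\pm\omega$ as $t\to\pm\infty$. For $x\geq0$ and $t$ large,
\[
\phi-\mathbf H_+=\big(\phi-H(\xi)\big)+\big(\omega-H(-\gamma(x+vt))\big).
\]
By \eqref{tokink} and the exponential convergence of $H$ to $\omega$, both terms and their first derivatives are $O(e^{-\sigma t-\gamma x})$. Since $\phi$ and $\mathbf H_+$ are even in $x$, this gives \eqref{elastic} as $t\to+\infty$. Since $\phi$ is odd in $t$, the same holds as $t\to-\infty$. The proof is complete. \qed

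\end{document}
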